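\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\seg}[2]{\langle #1,\dots,#2\rangle}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}

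\numberwithin{equation}{section}

\begin{document}

\title[Isolated unitary representations]{Some isolated unitary representations of classical groups which are not automorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct irreducible unitary representations of $p$-adic symplectic and split odd orthogonal groups which are isolated in the unitary dual but lie in no Arthur packet. This disproves a conjecture of Tadi\'c. It also shows that the unitary dual is not generated from the representations of Arthur type by unitary induction, complementary series and their limits.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The subject of this paper is the set of isolated points in the unitary dual of a classical $p$-adic group.
Such points cannot be reached by complementary series, so their unitarity must have another source.
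It has been expected that this source is always the theory of automorphic forms.

Let $F$ be a non-archimedean local field of characteristic $0$, and let $G_n$ be $\Sp_{2n}(F)$ or the split group $\SO_{2n+1}(F)$.
Tadi\'c conjectured that every isolated point of the unitary dual of $G_n$ is of Arthur type, is automorphic, and is of critical type (\cite[Conjecture 1.1]{T2}, \cite[Conjectures 8.15 and 8.16]{T3}).
Our main result is that all three assertions fail.

\begin{theorem} \label{thm: main}
Let $r\ge15$. Let $G$ be $\SO_{2n+1}(F)$ with $n=r(r+1)+84$, or $\Sp_{2n}(F)$ with $n=r(r+1)+86$.
Then $G$ has an irreducible unitary representation $\pi$ with the following properties.
\begin{enumerate}
\item \label{part: sol} If $\pi$ is a subquotient of a representation $\Pi$ which is parabolically induced from an irreducible representation of a proper Levi subgroup, then $\Pi$ has a non-unitary irreducible subquotient.
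\item \label{part: isol} $\pi$ is isolated in the unitary dual of $G$.
\item \label{part: notA} The infinitesimal character of $\pi$ is not that of an Arthur parameter, even if the summands of the parameter may be twisted by $\abs{\cdot}^x$, $\abs{x}<\frac12$.
\end{enumerate}
In particular, $\pi$ is not of Arthur type, and it is not a local component of a discrete automorphic representation of the corresponding split group over a number field.
\end{theorem}

Hazeltine, Jiang, Liu, Lo and Zhang \cite[Conjecture 1.1]{HJLLZ} have proposed that the unitary dual of $G$ is obtained from the representations of Arthur type by unitary induction, complementary series and limits of complementary series.\footnote{We follow the account of this conjecture in \cite[\S1]{LLW}. We make no claim about constructions which pass through a group larger than $G$.}
By part \ref{part: sol}, none of these operations can produce $\pi$. Hence this description of the unitary dual fails as well.

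To place the theorem, consider an irreducible subquotient of $\rho\abs{\cdot}^{x_1}\times\dots\times\rho\abs{\cdot}^{x_k}\rtimes\sigma$, $k>0$, where $\rho$ and $\sigma$ are supercuspidal, $\rho$ is self-dual and the $x_i$ are real.
Let $\alpha\ge0$ be the point at which $\rho\abs{\cdot}^\alpha\rtimes\sigma$ reduces.
The representation is of \emph{good parity} if all $x_i$ lie in $\alpha+\Z$. To be of \emph{critical type} it must in addition have $\alpha$ among the $\abs{x_i}$.
Atobe and M\'inguez \cite{AM} proved that unitary representations of good parity are of Arthur type.
Lo \cite{Lo} recently classified the unitary representations with all $x_i$ in $\alpha+\frac12+\Z$, in the case where $\sigma$ is the trivial representation of $G_0$.
The unitary dual is also known in the generic and unramified cases \cite{LMT, MT}, and the conjectures above have been verified in corank at most four \cite{T3, HJLLZ, LLW}.

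In our examples all $x_i$ lie in $\alpha+\frac12+\Z$, and $\alpha$ is larger than all the $\abs{x_i}$.
They have companions of good parity, which give our second result.

\begin{theorem} \label{thm: noncrit}
Let $r\ge16$. Let $G$ be $\Sp_{2n}(F)$ with $n=r(r+1)+84$, or $\SO_{2n+1}(F)$ with $n=r(r+1)+86$.
Then the unitary dual of $G$ has an isolated point which is of Arthur type but not of critical type.
\end{theorem}

The proof has two parts. The first is the observation that as long as $\alpha$ exceeds all the $\abs{x_i}$, unitarity does not depend on $\alpha$. In particular it does not depend on the parity.
This is proved by varying the parameter of a graded Hecke algebra.
Such deformations were used for tempered modules in \cite{CK}, and the constancy of the module category is implicit in \cite{VV}. (Compare also the conjecture in \cite[\S1]{LT}.)

The second and main part is to find a representation of good parity in this range which satisfies part \ref{part: sol} of Theorem \ref{thm: main}.
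Here we use the method by which Lapid and Tadi\'c \cite{LT} prove reducibility of $\tau\rtimes\sigma$.
They express the highest derivatives of an induced representation through the two-sided derivatives of $\tau$, and so reduce to the case where $\tau$ has very few derivatives.
We replace their hypothesis that the induced representation is irreducible by the hypothesis that all its subquotients are unitary.
For our $\pi$, this leaves $\tau$ with at most three derivatives, and a numerical argument shows that no such $\tau$ exists.

We have not tried to minimize the rank, and we do not know whether there are examples with Iwahori-fixed vectors.
As in \cite{AM}, we rely on Arthur's classification \cite{Ar}; see \cite{AGIKMS} for the status of its foundations.

Sections \ref{sec: GL} and \ref{sec: classical} contain the facts about derivatives that we need, together with a criterion for isolation.
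In \S\ref{sec: packets} we collect results on Arthur packets, which are mostly due to M\oe glin.
The deformation is carried out in \S\ref{sec: deform}.
In \S\ref{sec: isol} we construct the example and prove the two theorems.

\subsection{General notation}
Representations are complex, smooth and of finite length, and ``unitary'' means unitarizable.
We write $\pi\le\Pi$ for the order in the Grothendieck group, and $\times$, $\rtimes$ for normalized parabolic induction.
The twist of a representation $\tau$ of $\GL_k(F)$ by $\abs{\det}^x$ is denoted by $\tau[x]$.

Throughout, $\rho$ is an unramified character of $F^\times$ with $\rho^2=1$, and
\[
\Lambda=\delta+\Z,\qquad\delta\in\{0,\tfrac12\}.
\]
A \emph{word} is a finite sequence of elements of $\Lambda$, which are called its letters.
For $\bw=(x_1,\dots,x_k)$ we put $\check\bw=(-x_k,\dots,-x_1)$. We write $(x^k,\bw)$ for the word $\bw$ preceded by $k$ copies of $x$.

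Let $\one_y$ be the characteristic function of $y\in\Lambda$. For a finitely supported function $g$ on $\Lambda$ we put
\[
\check g(x)=g(-x),\qquad \kappa_g(x)=2g(x)-g(x-1)-g(x+1).
\]
Note that
\begin{equation} \label{eq: moment}
\sum_x x\,\kappa_g(x)=0.
\end{equation}

\section{The general linear group} \label{sec: GL}

\subsection{Derivatives}
Let $\tau$ be a representation of $\GL_k(F)$ whose supercuspidal support consists of characters $\rho[x]$, $x\in\Lambda$.
We say that $(x_1,\dots,x_k)$ is a word of $\tau$ if $\rho[x_1]\otimes\dots\otimes\rho[x_k]$ occurs in its minimal Jacquet module.
The words of $\tau_1\times\tau_2$ are the shuffles of the words of $\tau_1$ with those of $\tau_2$.

Write the semisimplified Jacquet modules of $\tau$ of types $(1,k-1)$ and $(k-1,1)$ as $\sum_x\rho[x]\otimes L_x(\tau)$ and $\sum_xR_x(\tau)\otimes\rho[x]$.
Let $\eps^l_x(\tau)$ (resp., $\eps^r_x(\tau)$) be the largest $i$ such that $L_x^i(\tau)\ne0$ (resp., $R_x^i(\tau)\ne0$).
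If $\tau$ is irreducible and $x\ne0$, then by \cite[\S2.2]{LT} there is an irreducible $\tau^\circ$ such that
\begin{equation} \label{eq: twosided}
\tau\hookrightarrow\rho[x]^{\times\eps^l_x(\tau)}\times\tau^\circ\times\rho[-x]^{\times\eps^r_{-x}(\tau)},\qquad L_x(\tau^\circ)=R_{-x}(\tau^\circ)=0.
\end{equation}

The next inequality is familiar in the theory of crystals (cf.~\cite{KS}).

\begin{lemma} \label{lem: convex}
Let $\tau$ be irreducible, and let $g(x)$ be the multiplicity of $\rho[x]$ in its supercuspidal support.
Then $\kappa_g(x)\le\eps^l_x(\tau)+\eps^r_x(\tau)$ for all $x$.
\end{lemma}

\begin{proof}
Let $p(x)$ (resp., $q(x)$) be the number of segments in the Zelevinsky multisegment of $\tau$ which begin (resp., end) at $\rho[x]$. Then
\[
\kappa_g(x)=\bigl(p(x)-p(x+1)\bigr)+\bigl(q(x)-q(x-1)\bigr).
\]
By a result of Jantzen and M\'inguez (see \cite[Theorem 5.11]{LM}), $\eps^l_x(\tau)$ is the number of segments beginning at $\rho[x]$ which are left over in a certain matching with the segments beginning at $\rho[x+1]$.
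Hence $\eps^l_x(\tau)\ge p(x)-p(x+1)$. Symmetrically, $\eps^r_x(\tau)\ge q(x)-q(x-1)$.
\end{proof}

\subsection{Speh representations} \label{sec: Speh}
If $(y,\dots,z)$ is a progression with step $1$ or $-1$, let $\seg yz$ be the irreducible subrepresentation of $\rho[y]\times\dots\times\rho[z]$. Its only word is $(y,\dots,z)$.

A \emph{block} is a triple $(A,B,\zeta)$ with $A,B\in\Lambda$, $A\ge B\ge0$ and $\zeta=\pm$. It stands for the representation $\rho\otimes S_{A+\zeta B+1}\otimes S_{A-\zeta B+1}$ of $W_F\times\SL_2(\C)\times\SL_2(\C)$, where $S_a$ is irreducible of dimension $a$.
We call $[B,A]\subset\Lambda$ the \emph{interval} of the block, and we call the block a \emph{singleton} if $A=B$.
The \emph{rows} of the block are the progressions
\[
\bigl(\zeta(B+i),\dots,-\zeta(A-i)\bigr),\qquad 0\le i\le A-B.
\]
Let $u(A,B,\zeta)$ be the Speh representation attached to the block. It embeds in the product of the representations $\seg{\zeta(B+i)}{-\zeta(A-i)}$, so each of its words is a shuffle of the rows.
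By \cite{KL}, each word begins with $\zeta B$ and ends with $-\zeta B$, and its second letter, if there is one, is not $\zeta B$.

\section{Classical groups} \label{sec: classical}

\subsection{}
For a representation $\Pi$ of $G_n$, let $\rho[x]\otimes D_x(\Pi)$ be the part of its semisimplified Jacquet module for $\GL_1(F)\times G_{n-1}$ on which $\GL_1(F)$ acts by $\rho[x]$.
Let $\eps_x(\Pi)$ be the largest $k$ such that $D_x^k(\Pi)\ne0$.
For $\bw=(x_1,\dots,x_k)$ we put $D_\bw=D_{x_k}\circ\dots\circ D_{x_1}$. It is standard that
\begin{gather}
D_xD_y=D_yD_x\quad\text{if }\abs{x-y}\ne1, \label{eq: commute}\\
D_x(\tau\rtimes\pi)=L_x(\tau)\rtimes\pi+R_{-x}(\tau)\rtimes\pi+\tau\rtimes D_x(\pi). \label{eq: Leibniz}
\end{gather}
If $\pi$ is irreducible and $x\ne0$, then there is an irreducible $\pi^\circ$ such that
\begin{equation} \label{eq: highest}
\pi\hookrightarrow\rho[x]^{\times\eps_x(\pi)}\rtimes\pi^\circ,\qquad D_x(\pi^\circ)=0.
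\end{equation}

The following lemma adapts the computation of \cite[\S3.2]{LT} to induced representations which may be reducible.
It says that a derivative of such a representation can be moved to the front of any word.

\begin{lemma} \label{lem: front}
Let $\Pi=\tau\rtimes\pi$ with $\tau$ and $\pi$ irreducible. Let $x\ne0$ and $k=\eps_x(\Pi)$. Then
\[
k=\eps^l_x(\tau)+\eps^r_{-x}(\tau)+\eps_x(\pi).
\]
Moreover, if $D_\bw(\Pi)\ne0$, then $D_{(x^k,\bw')}(\Pi)\ne0$ for some word $\bw'$ which is obtained from $\bw$ by deleting at most $k$ letters equal to $\pm x$.
\end{lemma}

\begin{proof}
Let $k'$ be the displayed sum and let $\Pi^\circ=\tau^\circ\rtimes\pi^\circ$.
By \eqref{eq: twosided}, \eqref{eq: highest} and \eqref{eq: Leibniz},
\[
\Pi\le\rho[x]^{\times k'}\rtimes\Pi^\circ,\qquad D_x(\Pi^\circ)=0,\qquad\Pi^\circ\le D_x^{k'}(\Pi).
\]
Hence $k=k'$. If $D_\bw(\Pi)\ne0$, then the first inequality and \eqref{eq: Leibniz} give $D_{\bw'}(\Pi^\circ)\ne0$ for some $\bw'$ as in the statement. Now apply the last inequality.
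\end{proof}

\subsection{A criterion for isolation}
Let $\sigma$ be an irreducible supercuspidal representation of some $G_m$.
We denote by $\Irr_\sigma$ the set of irreducible subquotients of the representations $\rho[x_1]\times\dots\times\rho[x_k]\rtimes\sigma$ with $k\ge0$ and $x_i\in\Lambda$.
The supercuspidal support of such a subquotient $\pi$ is recorded by the even function
\[
f_\pi=\sum_i(\one_{x_i}+\one_{-x_i}).
\]

\begin{definition}
A unitary $\pi\in\Irr_\sigma$ is \emph{solitary} if, whenever $\pi\le\tau\rtimes\pi'$ with $\pi'$ irreducible and $\tau$ an irreducible representation of $\GL_k(F)$, $k>0$, some irreducible subquotient of $\tau\rtimes\pi'$ is not unitary.
\end{definition}

By induction in stages, this is equivalent to part \ref{part: sol} of Theorem \ref{thm: main}.

\begin{lemma} \label{lem: isol}
A solitary representation is isolated in the unitary dual.
\end{lemma}

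\begin{proof}
Suppose that irreducible unitary representations $\pi_j\ne\pi$ converge to $\pi\in\Irr_\sigma$.
Points of the unitary dual are closed, and the supercuspidal support map is continuous with finite fibers \cite{T1}.
So we may assume that the support of $\pi_j$ is obtained from that of $\pi$ by adding to the exponents complex numbers which tend to $0$ and are not all zero.

For small $t\ne0$ the set $\rho[\Lambda+t]$ is disjoint from its contragredient.
Therefore, by Jantzen's decomposition \cite{J} and the irreducibility of induction from such a set \cite[\S6.1]{LT},
\[
\pi_j\simeq\tau_{1,j}[t_{1,j}]\times\dots\times\tau_{l_j,j}[t_{l_j,j}]\rtimes\theta_j,\qquad l_j>0,\quad t_{i,j}\to0.
\]
Here the $\tau_{i,j}$ are irreducible and supported in $\rho[\Lambda]$, and $\theta_j\in\Irr_\sigma$.
Their exponents are, up to sign, among those of $\pi$, so there are finitely many possibilities for them.
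After passing to a subsequence, they do not depend on $j$.

The characters of the $\pi_j$ then converge to the character of $\Pi=\tau_1\times\dots\times\tau_l\rtimes\theta$.
By a theorem of Mili\v ci\'c (\cite{Mi}, see also \cite{T1}), the irreducible subquotients of $\Pi$ are unitary and are exactly the limits of the sequence.
In particular $\pi\le\Pi$, and $\pi$ is not solitary.
\end{proof}

\section{Arthur packets} \label{sec: packets}

\subsection{}
In this section we assume that the reducibility point $\alpha$ of $(\rho,\sigma)$ lies in $\Lambda$, so that $\Irr_\sigma$ consists of representations of good parity.
The parameter $\phi_\sigma$ of $\sigma$ is multiplicity free, and its $\rho$-part is the sum of $\rho\otimes S_{2C+1}$ over $C\in\Lambda$, $0\le C<\alpha$ (see \cite{M4, X1}).

By a \emph{parameter} we mean an Arthur parameter $\psi$ of good parity whose part away from $\rho$, restricted to $W_F$ times the diagonal $\SL_2(\C)$, is the corresponding part of $\phi_\sigma$.
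This part is never altered below. The $\rho$-part of $\psi$ is a multiset of blocks.
The packet $\Pi_\psi$ consists of irreducible unitary representations \cite{Ar}.

\begin{theorem}[\cite{AM}] \label{thm: AM}
Every unitary $\pi\in\Irr_\sigma$ lies in $\Pi_\psi$ for some parameter $\psi$.
\end{theorem}

Here we have also used that the members of a packet have the infinitesimal character of its parameter \cite{M3}.
For the same reason, if $\pi\in\Irr_\sigma\cap\Pi_\psi$ and $0\le C\in\Lambda$, then
\begin{equation} \label{eq: cover}
\#\{\text{blocks of $\psi$ whose interval contains }C\}=f_\pi(C)-f_\pi(C+1)+\begin{cases}1&C<\alpha,\\0&C\ge\alpha.\end{cases}
\end{equation}

We call $\psi$ \emph{separated} if the intervals of its blocks are pairwise disjoint. (The usual term is discrete diagonal restriction.)
A total order on the blocks of $\psi$ is \emph{admissible} if $(A,B,\zeta)$ comes after $(A',B',\zeta)$ whenever $A>A'$ and $B>B'$.
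Given such an order, replace each block $(A,B,\zeta)$ by $(A+T,B+T,\zeta)$, where the integers $T\ge0$ are chosen so that the new intervals are disjoint and increasing.
We call the result $\psi_\gg$ a \emph{separation} of $\psi$.
Its \emph{lowering word} is the concatenation, over the blocks in increasing order and for each block over $j=T,T-1,\dots,1$, of the words $(\zeta(B+j),\dots,\zeta(A+j))$.

\begin{theorem} \label{thm: Moeglin}
Let $\psi$ be a parameter.
\begin{enumerate}
\item \label{part: cusp} Suppose that $\psi$ agrees with $\phi_\sigma$ away from $\rho$, and that its blocks are $(C,C,\zeta_C)$, $0\le C<\alpha$, with arbitrary signs $\zeta_C$. Then $\sigma\in\Pi_\psi$.
\item \label{part: DDR} Suppose that $\psi$ is separated, and let $(A,B,\zeta)$ be one of its blocks.
For $0\le l\le\frac12(A-B+1)$, let $\psi_l$ be obtained by replacing this block by the singletons $(C,C,\zeta)$, $B+l\le C\le A-l$.
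Then every member of $\Pi_\psi$ embeds in
\[
\seg{\zeta B}{-\zeta A}\times\dots\times\seg{\zeta(B+l-1)}{-\zeta(A-l+1)}\rtimes\pi'
\]
for some $l$ and some $\pi'\in\Pi_{\psi_l}$.
If $2l=A-B+1$, then for every $\pi'\in\Pi_{\psi_l}$ this representation has a subrepresentation in $\Pi_\psi$.
\item \label{part: dom} Let $\psi_\gg$ be a separation of $\psi$, with lowering word $\bu$.
For $\eta\in\Pi_{\psi_\gg}$, the representation $D_\bu(\eta)$ is irreducible or zero, and the non-zero ones make up $\Pi_\psi$.
\item \label{part: repeat} If a block $(A,B,\zeta)$ occurs twice in $\psi$, then every member of $\Pi_\psi$ is a subquotient of $u(A,B,\zeta)\rtimes\pi'$ for some irreducible $\pi'$.
\end{enumerate}
\end{theorem}

The first three parts are due to M\oe glin \cite{M1, M2, M4}; see \cite[\S6, \S7, \S8]{X2} respectively. The last part is \cite[Proposition 2.4.3]{Ar}.

\subsection{}
We draw two consequences of this theory.

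\begin{lemma} \label{lem: lower}
Let $(C,C,\zeta)$, $C\ge1$, be a block of $\psi$, and assume that no other block has the form $(A,C,\zeta)$.
Let $\psi'$ be obtained by replacing it by $(C-1,C-1,\zeta)$.
Then $D_{\zeta C}$ takes each member of $\Pi_\psi$ to $0$ or to a member of $\Pi_{\psi'}$, and every member of $\Pi_{\psi'}$ is obtained in this way.
\end{lemma}

\begin{proof}
Order the blocks of $\psi$ by increasing $B$. By the assumption, this order is also admissible for $\psi'$, and a separation of $\psi$ is a separation of $\psi'$.
The lowering word for $\psi'$ has one more letter, namely $\zeta C$.
Each letter after it has the form $\zeta y$ with $y\ge C+2$, or $-\zeta y$ with $y\ge C+1$.
By \eqref{eq: commute} the extra letter can be moved to the end. Now apply Theorem \ref{thm: Moeglin}(\ref{part: dom}).
\end{proof}

\begin{lemma} \label{lem: words}
Let $\pi\in\Pi_\psi$ and suppose that $D_\bw(\pi)\ne0$.
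Then the product of the representations $u(A,B,\zeta)$ over the blocks of $\psi$ has a word of the form $(\bw,\bw',\check\bw)$.
In particular, $\eps_x(\pi)$ is at most the number of blocks with $\zeta B=x$.
\end{lemma}

\begin{proof}
The argument is that of \cite[Proposition 8.3]{X2}.
Consider the sum of the members of $\Pi_\psi$ which give the same character of the component group as $\pi$. It is not annihilated by $D_\bw$.
By Arthur's character relations, it is a linear combination of endoscopic transfers of the stable characters attached to decompositions $\psi=\psi_1\oplus\psi_2$.
The stable character of $\psi_i$ transfers in turn to the twisted character of the product $\pi_{\psi_i}$ of the Speh representations attached to $\psi_i$.
(In the symplectic case one factor carries a quadratic twist, which we undo.)

Both transfers are compatible with Jacquet functors \cite[\S6 and Appendix C]{X1}. Under the first, $D_x$ corresponds to $D_x\otimes1+1\otimes D_x$. Under the second, it corresponds to the twisted form of $L_xR_{-x}$.
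Hence, for some decomposition, $\bw$ is a shuffle of words $\bw_1$ and $\bw_2$ such that $\pi_{\psi_i}$ survives the successive application of $L_xR_{-x}$ for the letters $x$ of $\bw_i$.
The first assertion follows by applying the geometric lemma to $\pi_{\psi_1}\times\pi_{\psi_2}$, in which the factors away from $\rho$ play no role.
The second follows from the first and \S\ref{sec: Speh}.
\end{proof}

\section{A deformation result} \label{sec: deform}

\subsection{}
Let $W_n$ be the group of signed permutations, with simple reflections $s_1,\dots,s_{n-1},t$ and with central longest element $w_0$.
For $\alpha>0$, the graded Hecke algebra $\HH_n(\alpha)=\C[X_1,\dots,X_n]\otimes\C[W_n]$ is defined by
\[
s_iX_i-X_{i+1}s_i=1,\qquad tX_n+X_nt=2\alpha,
\]
and the condition that each simple reflection commutes with the variables which it fixes.
A module is \emph{unitary} if it has an inner product for which $W_n$ acts unitarily and the adjoint of $X_i$ is $w_0X_iw_0$.
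Let $\mathcal M_n(\alpha,M)$ be the category of finite-dimensional modules on which all eigenvalues of the $X_i$ lie in the real interval $[-M,M]$.

\begin{proposition} \label{prop: deform}
Let $\alpha,\beta>M$. There is an equivalence $\mathcal M_n(\alpha,M)\to\mathcal M_n(\beta,M)$ which changes neither the underlying space nor the action of the $X_i$ and the $s_i$.
It commutes with parabolic restriction and induction, and a module is unitary if and only if its image is.
\end{proposition}

\begin{proof}
On the disc $U=\{\abs z<\min(\alpha,\beta)\}$ consider the holomorphic functions
\[
k(z)=\Bigl(\frac{\beta+z}{\alpha+z}\Bigr)^{1/2},\qquad h(z)=k(z)k(-z),\qquad p(z)=\frac{\beta-\alpha h(z)}z,
\]
where $k(0)>0$. Their Taylor coefficients are real. On $V\in\mathcal M_n(\alpha,M)$ we replace $t$ by
\[
t_\beta=p(X_n)+h(X_n)t.
\]

To check the relations, let $\mathcal K$ be the field of meromorphic functions on $U^n$.
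Recall from \cite[\S5]{L1} that $\HH_n(\alpha)$ embeds in the crossed product $\mathcal K\rtimes W_n$ by
\[
s_i\mapsto\bar s_i+\frac1{X_i-X_{i+1}}(1-\bar s_i),\qquad t\mapsto\bar t+\frac\alpha{X_n}(1-\bar t),
\]
where the bars denote the group elements in the crossed product.
The subalgebra generated by $\HH_n(\alpha)$ and the holomorphic functions is $\mathcal O(U^n)\otimes\C[W_n]$, and it acts on $V$ by the functional calculus.
Put $K=\prod_ik(X_i)$. Since $h(z)(z-\alpha)=(z-\beta)k(z)/k(-z)$, we have
\[
t_\beta=\frac\beta{X_n}+h(X_n)\frac{X_n-\alpha}{X_n}\,\bar t=K\Bigl(\bar t+\frac\beta{X_n}(1-\bar t)\Bigr)K^{-1}.
\]
As $K$ commutes with the $X_i$ and the $s_i$, the elements $X_i,s_i,t_\beta$ satisfy the relations of $\HH_n(\beta)$.
Interchanging $\alpha$ and $\beta$ gives the inverse functor.
The functor commutes with restriction to parabolic subalgebras, and hence with the adjoints of restriction.

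Suppose that $V$ is unitary, with inner product $\langle\ ,\ \rangle$.
As in \cite{BC2}, we pass to the non-degenerate Hermitian form $(v,v')=\langle w_0v,v'\rangle$, for which the $X_i$, the $s_i$ and $t$ are self-adjoint.
Since $h$ is even, $h(X_n)$ commutes with $t$. Hence $t_\beta$ is self-adjoint as well, and so is the operator $w_{0,\beta}$ by which $w_0$ acts in the new module.
It follows that $(w_{0,\beta}v,v')$ is a non-degenerate Hermitian form with the invariance properties required for $\HH_n(\beta)$.
It depends continuously on $\beta\in(M,\infty)$ and is positive definite for $\beta=\alpha$. Therefore it is positive definite for all $\beta$.
\end{proof}

\begin{corollary} \label{cor: scalar}
Let $n>0$, $\alpha>M$ and $0\ne V\in\mathcal M_n(\alpha,M)$. Then $X_1$ does not act on $V$ by a rational scalar.
\end{corollary}

\begin{proof}
By the proposition we may assume that $\alpha$ is transcendental.
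We have $X_{i+1}=s_iX_is_i-s_i$. So if $X_1$ acts by a rational scalar, then $X_n$ acts as an element of $\Q[W_n]$, and so does $tX_n+X_nt=2\alpha$.
But the eigenvalues of such an element are algebraic.
\end{proof}

\subsection{Unipotent representations}
Let $\alpha\in\frac12\Z$, $\alpha\ge2$, and put $r=\lceil\alpha\rceil-1$ and $m=r(r+1)$.
We take the groups $G_n$ to be symplectic if $\alpha\in\Z$, and orthogonal otherwise.
Let $\sigma_\alpha$ be the supercuspidal representation of $G_m$ which is compactly induced from the cuspidal unipotent representation of the reductive quotient of a hyperspecial subgroup.

\begin{theorem}[Lusztig, Barbasch--Moy, Barbasch--Ciubotaru] \label{thm: Hecke}
There is an unramified character $\rho=\rho_\alpha$, $\rho^2=1$, with the following property.
The category of representations of $G_{m+n}$ with supercuspidal supports of the form $(\rho[x_1],\dots,\rho[x_n];\sigma_\alpha)$, $x_i\in\R$, is equivalent to the category of finite-dimensional $\HH_n(\alpha)$-modules on which the $X_i$ have real eigenvalues.
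This support corresponds to the central character $W_n(x_1,\dots,x_n)$.
The equivalence is compatible with parabolic induction and Jacquet functors, and it matches the irreducible unitary objects.
\end{theorem}

Indeed, by \cite{L2} the Hecke algebra of the unipotent type in question is an affine Hecke algebra of type $\tilde C_n$.
Its parameters at the two ends are $q^{2r+1}$ and $q$ in the symplectic case, and $q^{2r+1}$ and $1$ in the orthogonal case, where $q$ is the order of the residue field.
The reduction of \cite{L1}, at a suitable $W_n$-fixed point, gives $\HH_n(r+1)$ and $\HH_n(r+\frac12)$ respectively.
Both steps preserve unitarity by \cite{BM} and \cite[\S1.2 and \S2]{BC1}.\footnote{Unipotent types are treated in \cite{BC1} for adjoint groups. The group $\operatorname{PGSp}$ has the same Hecke algebra as $\Sp$ here, because the non-trivial automorphism of the affine Dynkin diagram moves the parahoric subgroup of the type. A unitary module therefore gives a unitary representation of $\operatorname{PGSp}$, whose restriction contains the corresponding representation of $\Sp$. The converse implication holds for every type.}

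In particular, the reducibility point of $(\rho_\alpha,\sigma_\alpha)$ is $\alpha$.
We write $\Irr(\alpha)$ for the set $\Irr_{\sigma_\alpha}$ formed with $\rho_\alpha$ and the fixed $\Lambda$. We do not assume that $\alpha\in\Lambda$.

\begin{corollary} \label{cor: transfer}
Let $\pi\in\Irr(\alpha)$, and suppose that $f_\pi$ is supported in $[-M,M]$ with $M<\alpha$.
\begin{enumerate}
\item \label{part: move} If $\pi$ is solitary, then for every $\beta\in\frac12\Z$ with $\beta>M$ and $\beta\ge2$ there is a solitary $\pi_\beta\in\Irr(\beta)$ with $f_{\pi_\beta}=f_\pi$.
\item \label{part: two} If $D_0(\pi)=0$ and $\sum_x\eps_x(\pi)\le1$, then $\pi=\sigma_\alpha$.
\end{enumerate}
\end{corollary}

\begin{proof}
The equivalences of Theorem \ref{thm: Hecke} and Proposition \ref{prop: deform} preserve exponents, parabolic induction and unitarity. This gives the first part.

For the second, suppose that $\pi\ne\sigma_\alpha$. Then $\eps_x(\pi)=1$ for a single $x\ne0$, and all other derivatives vanish.
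By \eqref{eq: highest} and \eqref{eq: Leibniz}, the Jacquet module of $\pi$ with factor $\GL_1(F)$ is the irreducible representation $\rho[x]\otimes\pi^\circ$.
Hence $X_1$ acts on the corresponding module by a scalar in $\Lambda$, contrary to Corollary \ref{cor: scalar}.
\end{proof}

\section{An isolation result} \label{sec: isol}

From now on we put
\[
b=3+\delta,\qquad c=8+\delta,\qquad\alpha=16+\delta,
\]
and $\rho=\rho_\alpha$, $\sigma=\sigma_\alpha$. Thus $\alpha\in\Lambda$ and \S\ref{sec: packets} applies. Let
\[
\bv=(b,b-1,\dots,-b-3,\ \ b+1,b,\dots,-b-2).
\]
This word has $20+4\delta$ letters. Define a function $f=f_1+f_2$ on $\Lambda$ by
\[
f_1(x)=\max\bigl(0,\,8-\bigl|\abs x-c\bigr|\bigr),\qquad f_2(x)=\max\bigl(0,\min(4,\,b+4-\abs x)\bigr).
\]
Then $f_2(x)$ is the number of occurrences of $x$ in $(\bv,\check\bv)$.
The function $f$ is supported in $[1-\alpha,\alpha-1]$, and
\begin{equation} \label{eq: kappaf}
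\kappa_f=(P+\check P)-(Q+\check Q),\qquad\text{where }P=\one_b+2\cdot\one_c,\quad Q=\one_\delta+\one_{b+4}+\one_\alpha.
\end{equation}

Our goal in this section is the following.

\begin{theorem} \label{thm: solitary}
There is a solitary $\pi\in\Irr(\alpha)$ with $f_\pi=f$.
\end{theorem}

\subsection{}
Let $\U$ be the set of unitary $\theta\in\Irr(\alpha)$ with $f_\theta=f$.

\begin{lemma} \label{lem: exist}
There is $\pi\in\U$ with $D_\bv(\pi)\ne0$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm: Moeglin}(\ref{part: cusp}), $\sigma$ lies in the packet of the parameter with blocks $(C,C,+)$ for $\delta\le C<c$ and $(C,C,-)$ for $c\le C<\alpha$.
Raise each of the eight blocks of sign $+$ by $8$, one unit at a time, beginning with the highest block.
Lemma \ref{lem: lower} applies at each step.
We arrive at the parameter $\psi_1$ with blocks $(C,C,\pm)$, $c\le C\le c+7$, and at $\pi_1\in\Pi_{\psi_1}$ which has $\sigma$ as an iterated derivative.
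The letters involved are $\delta+i+j$ with $0\le i\le7$ and $1\le j\le8$. Hence $\pi_1\in\Irr(\alpha)$ and $f_{\pi_1}=f_1$.

Let $\psi_{1,\gg}$ be a separation of $\psi_1$ with lowering word $\bu$, and write $\pi_1=D_\bu(\eta_1)$ with $\eta_1\in\Pi_{\psi_{1,\gg}}$.
Let $\psi$ and $\psi_\gg$ be obtained from $\psi_1$ and $\psi_{1,\gg}$ by adding the block $(b+3,b,+)$, that is, $\rho\otimes S_{2b+4}\otimes S_4$.
Then $\psi_\gg$ is a separation of $\psi$, with the same lowering word.
By Theorem \ref{thm: Moeglin}(\ref{part: DDR}) with $l=2$, there is $\eta\in\Pi_{\psi_\gg}$ such that
\[
\eta\hookrightarrow\seg b{-b-3}\times\seg{b+1}{-b-2}\rtimes\eta_1.
\]
Thus $\eta_1\le D_\bv(\eta)$.
The letters of $\bu$ have absolute value greater than $c=b+5$, so $D_\bu$ commutes with $D_\bv$.
Hence $\pi=D_\bu(\eta)$ satisfies $\pi_1\le D_\bv(\pi)$. In particular $\pi\ne0$, so $\pi\in\Pi_\psi$. Moreover $\pi\in\Irr(\alpha)$ and $f_\pi=f_1+f_2$.
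\end{proof}

\subsection{}
Let $\theta\in\U$. By Theorem \ref{thm: AM}, $\theta\in\Pi_\psi$ for some parameter $\psi$. By \eqref{eq: cover}, for any such $\psi$,
\begin{equation} \label{eq: shape}
\text{the intervals of $\psi$ cover $[b,b+3]$ once, $[c,c+7]$ twice, and nothing else.}
\end{equation}
We call a block \emph{small} if its interval lies in $[b,b+3]$, and \emph{large} otherwise.
By Lemma \ref{lem: words},
\begin{equation} \label{eq: first}
\eps_x(\theta)\le1\ \text{ if }\abs x\in[b,b+3],\qquad\eps_x(\theta)=0\ \text{ if }\abs x\notin[b,b+3]\cup[c,c+7].
\end{equation}
The next two lemmas determine which derivatives can precede $\bv$.

\begin{lemma} \label{lem: small}
Let $\theta\in\U$ and $\abs x\in[b,b+3]$. Let $\bv'$ be obtained from $\bv$ by deleting at most one letter equal to $\pm x$.
If $D_{(x,\bv')}(\theta)\ne0$, then $x=b$.
\end{lemma}

\begin{proof}
Let $\bw=(x,\bv')$ and $\theta\in\Pi_\psi$.
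By Lemma \ref{lem: words}, some shuffle of words of the Speh representations of $\psi$ has the form $(\bw,\bw',\check\bw)$.
A word of a large block begins and ends with letters of absolute value at least $c$. So the large blocks contribute nothing to $\bw$ or to $\check\bw$.

The small blocks have four rows in total, and each row contains every $y$ with $\abs y\le b-1$ exactly once.
In $(\bw,\check\bw)$, the letters with $\abs y\le b-1$ form four consecutive copies of the decreasing word $(b-1,\dots,1-b)$.
Hence all such entries of the four rows are used in $(\bw,\check\bw)$.
A small block of sign $-$ would then give an increasing subsequence of these four copies of length $2b-1\ge5$, which is impossible.
So all small blocks have sign $+$.

The four rows are therefore $(y,y-1,\dots,-\bar y)$, $y\in[b,b+3]$, where $y\mapsto\bar y$ is the involution which reverses the interval of each small block.
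We call this row number $y$.
The word $\bw$ is a shuffle of initial parts of the rows, and $x$ is the left endpoint of one of the intervals. We exclude three cases.

Suppose that $x=b+1$. Then row number $b$ ends at $-b$.
The letters $b+2$ and $b+3$ do not occur in $\bw$, so the rows with these numbers are not used.
Hence $-b-2$ occurs at most once in $\bw$. But it occurs twice in $\bv'$.

Suppose that $x=b+2$. Then the involution preserves $\{b,b+1\}$, so the letter $-b-3$ of $\bw$ comes from row number $b+2$ or $b+3$.
It must then be preceded in $\bw$ by a letter $b+1$, and it is not.

Suppose that $x=b+3$. Then the involution fixes $b+3$, so at most one of the rows numbered $b$ and $b+1$ contains $-b-2$.
Since $b+2$ does not occur in $\bw$, the other two rows contribute only the letter $b+3$.
Hence $-b-2$ occurs at most once in $\bw$, whereas it again occurs twice in $\bv'$.
\end{proof}

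\begin{lemma} \label{lem: large}
Let $\theta\in\U$, $\abs x\ge c$ and $k\ge1$. If $D_{(x^k,\bv)}(\theta)\ne0$, then $x=\pm c$ and $k=1$.
\end{lemma}

\begin{proof}
Call $\eta\in\Irr(\alpha)$ \emph{tight} if $D_\bv(\eta)\ne0$ and $f_\eta(\delta)=4$.
The second condition says that $\bv$ accounts for all the exponents $\pm\delta$ of $\eta$. We claim that
\begin{equation} \label{eq: tight}
\eta\not\le\seg yz\rtimes\eta'\quad\text{if $\eta$ is tight, $yz<0$ and $\abs y,\abs z>b+3$.}
\end{equation}
Indeed, suppose the contrary, where we may take $\eta'$ irreducible.
By \eqref{eq: Leibniz}, $D_\bv(\seg yz\rtimes\eta')=\seg yz\rtimes D_\bv(\eta')$.
Since $\delta$ lies between $y$ and $z$, we have $f_{\eta'}(\delta)<4$, and so $D_\bv(\eta')=0$. This is a contradiction.

Let $\theta\in\Pi_\psi$. Order the blocks by increasing $B$, and choose a separation $\psi_\gg$ which does not move the small blocks. This is possible by \eqref{eq: shape}.
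Let $(y_1,\dots,y_N)$ be the lowering word, and write $\theta=D_{(y_1,\dots,y_N)}(\eta_0)$ with $\eta_0\in\Pi_{\psi_\gg}$.
Put $y_{N+1}=x$ and $\eta_i=D_{(y_1,\dots,y_i)}(\eta_0)$ for $i\le N+1$.
All the $\abs{y_i}$ are at least $c=b+5$. So $D_\bv(\eta_i)\ne0$, by \eqref{eq: commute} and the hypothesis.
As $f(\delta)=4$, each $\eta_i$ is tight once it is known to be irreducible.

We show by induction on $i$ that $\eta_i$ is irreducible and lies in the packet of a parameter which has the same small blocks as $\psi$, and whose large blocks are pairwise distinct singletons.

For $i=0$, apply Theorem \ref{thm: Moeglin}(\ref{part: DDR}) to the large blocks of $\psi_\gg$, one after another.
By \eqref{eq: tight}, only $l=0$ can occur. So each of them can be replaced by singletons, and the parameter remains separated.

For the induction step, write $y_{i+1}=\zeta C$ with $C\ge c$.
By Lemma \ref{lem: words}, $(C,C,\zeta)$ is a block of the parameter of $\eta_i$.
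By Lemma \ref{lem: lower}, $\eta_{i+1}$ is irreducible and lies in the packet obtained by lowering this block to $(C-1,C-1,\zeta)$.
If the new block were repeated, Theorem \ref{thm: Moeglin}(\ref{part: repeat}) would give $\eta_{i+1}\le\seg{\zeta(C-1)}{-\zeta(C-1)}\rtimes\eta'$ for some $\eta'$.
This contradicts \eqref{eq: tight}, because $C-1>b+3$. The induction is complete.

By \eqref{eq: shape}, the large blocks of the parameter so obtained for $\eta_N=\theta$ are exactly the $(C,C,\pm)$ with $c\le C\le c+7$.
The last step lowers one of them without creating a repetition, and this forces $\abs x=c$.
Finally $k=1$ by Lemma \ref{lem: words}.
\end{proof}

\subsection{Proof of Theorem \ref{thm: solitary}}
Let $\pi$ be as in Lemma \ref{lem: exist}, and suppose that it is not solitary.
Then $\pi\le\Pi=\tau\rtimes\pi'$, where $\tau$ and $\pi'$ are irreducible, $\tau$ has positive degree, and all irreducible subquotients of $\Pi$ lie in $\U$.
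Note that $D_\bv(\Pi)\ne0$. We first show that
\begin{equation} \label{eq: three}
\eps_x(\Pi)\le1\ \text{ for }x\in\{b,c,-c\},\qquad\eps_x(\Pi)=0\ \text{ for all other }x.
\end{equation}
Suppose that $k=\eps_x(\Pi)>0$. By \eqref{eq: first}, either $\abs x\in[b,b+3]$ and $k=1$, or $\abs x\ge c$.
By Lemma \ref{lem: front}, some $\theta\in\U$ satisfies $D_{(x^k,\bv')}(\theta)\ne0$, where $\bv'$ is obtained from $\bv$ by deleting at most $k$ letters $\pm x$.
In the first case Lemma \ref{lem: small} gives $x=b$.
In the second case $\bv'=\bv$, and Lemma \ref{lem: large} gives $x=\pm c$ and $k=1$. This proves \eqref{eq: three}.

In particular $D_0(\Pi)=0$, so $L_0(\tau)$, $R_0(\tau)$ and $D_0(\pi')$ vanish by \eqref{eq: Leibniz}.
Thus the formula for $\eps_x(\Pi)$ in Lemma \ref{lem: front} holds for every $x$. Put
\[
e(x)=\eps^l_x(\tau)+\eps^r_x(\tau).
\]
Then $\sum_xe(x)+\sum_x\eps_x(\pi')\le3$. The first sum is at least $2$, since $\tau$ has a left and a right derivative.
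By Corollary \ref{cor: transfer}(\ref{part: two}), it follows that $\pi'=\sigma$.

Consequently $f=g+\check g$, where $g(x)$ is the multiplicity of $\rho[x]$ in the support of $\tau$.
By Lemma \ref{lem: convex}, the integer-valued function $d=e-\kappa_g$ is non-negative.
From \eqref{eq: three} and \eqref{eq: kappaf} we get
\[
e+\check e\le P+\check P,\qquad d+\check d=(e+\check e)-(P+\check P)+(Q+\check Q).
\]
The supports of $P+\check P$ and $Q+\check Q$ are disjoint and $d\ge0$. Hence
\[
e+\check e=P+\check P,\qquad d+\check d=Q+\check Q.
\]
On the other hand, $\sum_xx\,e(x)=\sum_xx\,d(x)$ by \eqref{eq: moment}. Therefore, for some choice of signs,
\[
\pm b\pm c\pm c=\pm\delta\pm(b+4)\pm\alpha.
\]
The absolute value of the left-hand side is $3+\delta$, $13+\delta$ or $19+3\delta$.
That of the right-hand side is $9\pm\delta$ or $23+2\delta\pm\delta$.
These lists are disjoint for $\delta\in\{0,\frac12\}$. This contradiction proves the theorem. \qed

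\subsection{Proof of Theorems \ref{thm: main} and \ref{thm: noncrit}}
Let $\beta\in\frac12\Z$ with $\beta>15+\delta$.
By Theorem \ref{thm: solitary} and Corollary \ref{cor: transfer}(\ref{part: move}), there is a solitary $\pi_\beta\in\Irr(\beta)$ with $f_{\pi_\beta}=f$.
It is isolated by Lemma \ref{lem: isol}.
It has $64+(20+4\delta)$ exponents, so it is a representation of $G_n$ with
\[
n=r(r+1)+84+4\delta,\qquad r=\lceil\beta\rceil-1.
\]

For Theorem \ref{thm: noncrit}, take $\delta=0$, $\beta=r+1$ in the symplectic case, and $\delta=\frac12$, $\beta=r+\frac12$ in the orthogonal case.
Then $\beta\in\Lambda$, so $\pi_\beta$ is of Arthur type by Theorem \ref{thm: AM}. It is not of critical type, since $f(\beta)=0$.

For Theorem \ref{thm: main}, take $\delta=0$, $\beta=r+\frac12$ in the orthogonal case, and $\delta=\frac12$, $\beta=r+1$ in the symplectic case.
Parts \ref{part: sol} and \ref{part: isol} have been proved.
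Now $\beta\notin\Lambda$, so $\sigma_\beta$ contributes no character $\rho_\beta[y]$ with $y\in\Lambda$ to the infinitesimal character of $\pi_\beta$.
The multiplicity of such a character is therefore $f(y)$.

Consider, on the other hand, an Arthur parameter whose summands are twisted by characters $\abs{\cdot}^x$ with $\abs x<\frac12$.
Only untwisted summands $\rho_\beta\otimes S_a\otimes S_{a'}$ contribute characters $\rho_\beta[y]$ with $y\in\Lambda$ to its infinitesimal character.
So their multiplicities are weight multiplicities of a representation of $\SL_2(\C)$, and they do not increase with $\abs y$.
Since $f(\delta)=4<8=f(c)$, part \ref{part: notA} follows.

Finally, by \cite[Theorem 1.5.2]{Ar}, a local component of a discrete automorphic representation lies in the packet of such a parameter, and hence has its infinitesimal character. So $\pi_\beta$ is not such a component. \qed

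\begin{thebibliography}{AGIKMS}

\bibitem[Ar]{Ar} J.~Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ. 61, 2013.

\bibitem[AGIKMS]{AGIKMS} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez and S.~W.~Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.

\bibitem[AM]{AM} H.~Atobe and A.~M\'inguez, \emph{Unitary dual of $p$-adic split $\SO_{2n+1}$ and $\Sp_{2n}$: the good parity case (and slightly beyond)}, arXiv:2505.09991.

\bibitem[BC1]{BC1} D.~Barbasch and D.~Ciubotaru, \emph{Unitary equivalences for reductive $p$-adic groups}, Amer. J. Math. 135 (2013); arXiv:0909.5241.

\bibitem[BC2]{BC2} D.~Barbasch and D.~Ciubotaru, \emph{Star operations for affine Hecke algebras}, in: Representation theory, automorphic forms \& complex geometry, International Press.

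\bibitem[BM]{BM} D.~Barbasch and A.~Moy, \emph{Reduction to real infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc. 6 (1993).

\bibitem[CK]{CK} D.~Ciubotaru and S.~Kato, \emph{Tempered modules in exotic Deligne--Langlands correspondence}, Adv. Math. 226 (2011).

\bibitem[HJLLZ]{HJLLZ} A.~Hazeltine, D.~Jiang, B.~Liu, C.-H.~Lo and Q.~Zhang, \emph{On Arthur representations and the unitary dual}, arXiv:2410.11806.

\bibitem[J]{J} C.~Jantzen, \emph{On supports of induced representations for symplectic and odd-orthogonal groups}, Amer. J. Math. 119 (1997).

\bibitem[KS]{KS} M.~Kashiwara and Y.~Saito, \emph{Geometric construction of crystal bases}, Duke Math. J. 89 (1997).

\bibitem[KL]{KL} A.~Kret and E.~Lapid, \emph{Jacquet modules of ladder representations}, C. R. Math. Acad. Sci. Paris 350 (2012).

\bibitem[LM]{LM} E.~Lapid and A.~M\'inguez, \emph{On parabolic induction on inner forms of the general linear group over a non-archimedean local field}, Selecta Math. 22 (2016).

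\bibitem[LMT]{LMT} E.~Lapid, G.~Mui\'c and M.~Tadi\'c, \emph{On the generic unitary dual of quasisplit classical groups}, Int. Math. Res. Not. (2004).

\bibitem[LT]{LT} E.~Lapid and M.~Tadi\'c, \emph{Some results on reducibility of parabolic induction for classical groups}, Amer. J. Math. 142 (2020); section numbers refer to arXiv:1703.09475v1.

\bibitem[LLW]{LLW} B.~Liu, C.-H.~Lo and B.~Wen, \emph{On corank 4 unitary representations of classical groups}, arXiv:2603.22255.

\bibitem[Lo]{Lo} C.-H.~Lo, \emph{On unitary representations of $p$-adic $\Sp_{2n}$ and $\SO_{2n+1}$ of purely bad parity}, arXiv:2610.41742.

\bibitem[L1]{L1} G.~Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. 2 (1989).

\bibitem[L2]{L2} G.~Lusztig, \emph{Classification of unipotent representations of simple $p$-adic groups}, Int. Math. Res. Not. (1995).

\bibitem[Mi]{Mi} D.~Mili\v ci\'c, \emph{On $C^*$-algebras with bounded trace}, Glasnik Mat. 8 (1973).

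\bibitem[M1]{M1} C.~M\oe glin, \emph{Sur certains paquets d'Arthur et involution d'Aubert--Schneider--Stuhler g\'en\'eralis\'ee}, Represent. Theory 10 (2006).

\bibitem[M2]{M2} C.~M\oe glin, \emph{Paquets d'Arthur discrets pour un groupe classique $p$-adique}, Contemp. Math. 489 (2009).

\bibitem[M3]{M3} C.~M\oe glin, \emph{Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands}, J. Lie Theory 19 (2009).

\bibitem[M4]{M4} C.~M\oe glin, \emph{Multiplicit\'e 1 dans les paquets d'Arthur aux places $p$-adiques}, Clay Math. Proc. 13 (2011).

\bibitem[MT]{MT} G.~Mui\'c and M.~Tadi\'c, \emph{Unramified unitary duals for split classical $p$-adic groups; the topology and isolated representations}, Clay Math. Proc. 13 (2011).

\bibitem[T1]{T1} M.~Tadi\'c, \emph{Geometry of dual spaces of reductive groups (non-archimedean case)}, J. Analyse Math. 51 (1988).

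\bibitem[T2]{T2} M.~Tadi\'c, \emph{On unitarizability and Arthur packets}, Manuscripta Math. 169 (2022); arXiv:2010.14899.

\bibitem[T3]{T3} M.~Tadi\'c, \emph{Unitarizability in corank three for classical $p$-adic groups}, Mem. Amer. Math. Soc. 286 (2023); arXiv:2006.12609.

\bibitem[VV]{VV} M.~Varagnolo and E.~Vasserot, \emph{Canonical bases and affine Hecke algebras of type B}, Invent. Math. 185 (2011).

\bibitem[X1]{X1} B.~Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $Sp(N)$ and $SO(N)$}, Manuscripta Math. 154 (2017).

\bibitem[X2]{X2} B.~Xu, \emph{On M\oe glin's parametrization of Arthur packets for $p$-adic quasisplit $Sp(N)$ and $SO(N)$}, Canad. J. Math. 69 (2017); arXiv:1507.08024.

\end{thebibliography}

\end{document}
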